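\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\unit}{\mathds{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\sW}{s\mathcal{W}}
\newcommand{\sss}{\mathrm{ss}}
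\newcommand{\an}{\mathrm{an}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ra}{\mathrm{ra}}
\newcommand{\FP}{\mathrm{d}}
\newcommand{\Vect}{\mathrm{vect}}
\newcommand{\sVect}{\mathrm{svect}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\oB}{\overline{\B}}
\newcommand{\tB}{\widetilde{\B}}
\newcommand{\bs}{\boxtimes_s}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}

\title{The Witt group of braided finite tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\W$ be the Witt group of nondegenerate braided finite tensor categories
over $\CC$, and let $\W^{\sss}$ be the subgroup formed by fusion categories. We
prove that $\W$ is the direct sum of $\W^{\sss}$, a free abelian group of
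infinite rank, and an elementary abelian $2$-group. In particular, the order of
every torsion element of $\W$ divides $32$. The proof replaces commutative
algebras by tensor subcategories of their categories of modules.

For each prime $\ell\geq11$, we obtain from quantum $\mathfrak{so}_{\ell+1}$ a
non-semisimple modular category with no nontrivial simple commutative algebra.
The classes of these categories are linearly independent modulo $\W^{\sss}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\B_1$ and $\B_2$ be nondegenerate braided finite tensor categories over
$\CC$. They are \emph{Witt equivalent} if
$\B_1\boxtimes\Z(\C_1)\simeq\B_2\boxtimes\Z(\C_2)$ for some finite tensor
categories $\C_1$ and $\C_2$. The equivalence classes form an abelian group
$\W$ \cite{LW,SY24}. Nondegenerate categories are invertible objects of a
higher Morita category \cite{BJSS}, and $\W$ is the Picard group of a finite
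version of that category \cite{DS}.

The semisimple theory is well developed. Davydov--M\"uger--Nikshych--Ostrik
\cite{DMNO} introduced the Witt group $\W^{\sss}$ of nondegenerate braided
fusion categories. Davydov--Nikshych--Ostrik \cite{DNO} determined its
structure and showed that its torsion subgroup has exponent $32$.

Much less is known about $\W$. Call a braided finite tensor category
\emph{anisotropic} if $\unit$ is its only simple commutative algebra; the usual
term is ``completely anisotropic''. Ostrik and Utiralova \cite{OU} proved that
each class in $\W$ has a unique anisotropic representative, so that
$\W^{\sss}$ is a subgroup of $\W$. They also showed that $\W^{\sss}\neq\W$, by
analyzing one category attached to quantum $G_2$. To our knowledge, it has
remained open which orders occur in $\W$, whether $\W^{\sss}$ is a direct
summand, and whether $\W/\W^{\sss}$ is finitely generated. The lack of a
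non-semisimple counterpart of \cite{DNO} is noted in \cite[\S8]{Zue}. For
results in positive characteristic, see \cite{YWZ}.

\subsection*{The structure of the Witt group}
Our main result answers these three questions.

\begin{theorem}\label{thm:main}
There are an infinite set $I$ and a possibly empty set $I'$ such that
\[
  \W\cong\W^{\sss}\oplus\ZZ^{(I)}\oplus(\ZZ/2)^{(I')},
\]
by an isomorphism that is the identity on $\W^{\sss}$. In particular, the
torsion subgroup of $\W$ has exponent $32$.
\end{theorem}

We deduce the decomposition from a complete list of relations among slightly
degenerate categories (Theorem~\ref{thm:super}). That $I$ is infinite follows
from an explicit family.

\begin{theorem}\label{thm:family}
For every prime $\ell=2n-1\geq11$, there is a non-semisimple anisotropic
modular category $\B_\ell$ with $n^2+1$ simple objects and no tensor
subcategories other than $\Vect$ and $\B_\ell$. The classes $[\B_\ell]$ are
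linearly independent over $\ZZ$ in $\W/\W^{\sss}$.
\end{theorem}

\subsection*{The method}
Proposition~\ref{prop:kernel} uses a dimension formula from the Galois
correspondence of Shimizu and Yadav \cite{SY26}. This correspondence turns subalgebras of a simple commutative algebra into tensor
subcategories of its category of modules, and these can be compared by their
Frobenius--Perron dimensions. An anisotropic category embeds in every tensor
category to which it maps centrally. A Witt relation therefore becomes a
statement about the intersection of two central subcategories. From that point
on we follow the plan of \cite{DNO}: we pass to categories over $\sVect$ and
factor them into primes. The non-semisimple primes are located by the groups
$\Ext^1(\unit,X)$.

The categories $\B_\ell$ come from the subregular cell of tilting modules for
quantum $\mathfrak{so}_{2n}$. Abelian envelopes of this kind are due to
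Coulembier--Etingof--Ostrik \cite{CEO}, building on \cite{BEO}, and the example
of \cite{OU} is of the same kind. Our contribution is the proof of anisotropy.
If $\unit$ is a direct summand of a commutative algebra $A$, we show that
certain free $A$-modules are simple and compare their dimensions. This idea
goes back to Ocneanu in the semisimple case; see \cite{Sch}. Otherwise, we show
that $A$ is too large for its category of local modules to exist.

\subsection*{Organization}
Section~\ref{sec:prelim} lists the results that we use.
Section~\ref{sec:central} compares anisotropic categories by means of
Frobenius--Perron dimensions. Section~\ref{sec:structure} establishes the
decomposition of $\W$. In Section~\ref{sec:family}, we construct the categories
$\B_\ell$ and complete the proofs of both theorems.

\section{Preliminaries}\label{sec:prelim}

We work over $\CC$ and follow the terminology of \cite{EGNO}. The
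Frobenius--Perron dimension of an object or a category is denoted by $\FP$, and
a right adjoint of $F$ by $F^{\ra}$.

\subsection{Tensor subcategories}
Tensor subcategories are full and closed under subquotients. In a finite tensor
category $\C$ we have $\Ext^1(\unit,\unit)=0$, and $\FP(\C)/\FP(\D)$ is an
algebraic integer for every tensor subcategory $\D$ \cite{EO}. If $\D$ is
central, that is, its inclusion lifts to a braided functor $\D\to\Z(\C)$, then
\begin{equation}\label{eq:join}
  \FP(\D\cap\E)\,\FP(\D\vee\E)=\FP(\D)\,\FP(\E)
\end{equation}
for every tensor subcategory $\E$; see \cite[Lemma~4.8]{Sh19} and
\cite[\S3]{SY26}.

Let $\B$ be a braided finite tensor category. We write $\oB$ for its reverse
and $\D'$ for the centralizer of $\D\subseteq\B$. By \cite[Theorem~4.9]{Sh19},
\begin{equation}\label{eq:centralizer}
  \FP(\D)\,\FP(\D')=\FP(\B)\,\FP(\D\cap\B').
\end{equation}
We call $\B$ \emph{nondegenerate} if $\B'=\Vect$ and \emph{slightly degenerate}
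if $\B'=\sVect$. The odd line in $\sVect$ is denoted by $\psi$.

\subsection{Commutative algebras and local modules}
The following facts are due to Shimizu and Yadav and rest on \cite{CSZ}; see
\cite{SY24} and \cite[\S2.4, Theorem~2.8 and \S4.4]{SY26}.

\begin{theorem}\label{thm:algebras}
Let $A$ be a simple commutative algebra in $\B$, and set $A'=A\cap\B'$.
\begin{enumerate}
\item We have $\Hom(\unit,A)=\CC$, and every subalgebra of $A$ is simple.
\item The categories $\B_A$ and $\B_A^{\loc}$ are finite tensor categories, with
\[
  \FP(\B_A)=\frac{\FP(\B)}{\FP(A)},\qquad
  \FP(\B_A^{\loc})=\frac{\FP(\B)\FP(A')}{\FP(A)^2},\qquad
  (\B_A^{\loc})'\simeq\B'_{A'}.
\]
\item Simple commutative algebras in $\B_A^{\loc}$ are the same as simple
commutative algebras in $\B$ containing $A$, and they have the same local
modules.
\item If $\B$ is nondegenerate, then $[\B_A^{\loc}]=[\B]$ in $\W$.
\end{enumerate}
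Moreover, if $F:\B\to\C$ is a surjective central tensor functor, then
$F^{\ra}(\unit)$ is a simple commutative algebra whose category of modules is
$\C$.
\end{theorem}

For subobjects $X$ and $Y$ of an algebra, $XY$ denotes the image of
$X\otimes Y$ under multiplication.

\begin{lemma}\label{lem:elementary}
Let $A$ be a simple commutative algebra in $\B$.
\begin{enumerate}
\item The group of algebra automorphisms of $A$ is finite.
\item If $X,Y\subseteq A$ are simple subobjects with $XY=\unit$, then $X$ is
invertible.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By adjunction, automorphisms of $A$ give distinct algebra maps from the
free module $A\otimes A$ to the unit of $\B_A$. These are linearly independent
by Dedekind's argument.

(2) Let $e:X\otimes Y\to\unit$ and $e':Y\otimes X\to\unit$ be the products.
The map $e$ identifies $Y$ with a dual of $X$. Associativity gives
$e\otimes\id_X=\id_X\otimes e'$. By duality, $\id_{Y\otimes X}$ then factors
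through $\unit$.
\end{proof}

\subsection{The Galois correspondence}
We use the correspondence in the following form.

\begin{theorem}[{\cite[Proposition~4.6 and Theorem~4.12]{SY26}}]\label{thm:galois}
Let $L$ be a simple commutative algebra in a nondegenerate category $\Z$. For a
subalgebra $A\subseteq L$, let $\beta(A)$ be the image of the central functor
$-\otimes_AL:\Z_A^{\loc}\to\Z_L$, corestricted to that image. Then $\beta$ is an
order-reversing bijection from the subalgebras of $L$ to the tensor
subcategories of $\Z_L$ containing $\Z_L^{\loc}$, and
\[
  \beta(A)\simeq(\Z_A^{\loc})_L,\qquad
  \FP(\beta(A))=\frac{\FP(\Z)}{\FP(A)\FP(L)}.
\]
\end{theorem}

Here centrality refers to the free module functor $\Z_A^{\loc}\to\beta(A)$. We
combine this with \cite[Theorem~5.13]{OU}: every simple commutative algebra in
$\Z(\C)$ is contained in a simple commutative algebra $L$ with
$\FP(L)=\FP(\C)$.

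\section{Anisotropic categories as central subcategories}\label{sec:central}

\begin{lemma}\label{lem:embedding}
\begin{enumerate}
\item Every central tensor functor from an anisotropic category is fully
faithful.
\item A symmetric tensor subcategory of an anisotropic category is $\Vect$ or
$\sVect$.
\item Let $\B_1,\B_2$ be anisotropic, and let $G_i:\B_i\to\Z(\C)$ be braided
tensor functors whose images centralize each other. Regard $\B_1$ and $\B_2$ as
subcategories of $\C$ by \textup{(1)}. Then the two braidings on $\B_1\cap\B_2$
are reverse to each other.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Corestrict the functor to its image and apply the last assertion of
Theorem~\ref{thm:algebras}.

(2) Such a subcategory is anisotropic, and it has a symmetric tensor functor to
$\sVect$ by Deligne's theorem \cite{Del}. Now apply (1).

(3) Let $X,Y\in\B_1\cap\B_2$. The first braiding $X\otimes Y\to Y\otimes X$ is
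the half-braiding of $G_1(X)$ at $Y$. The second braiding
$Y\otimes X\to X\otimes Y$ is the half-braiding of $G_2(Y)$ at $X$. Their
composite is the double braiding of $G_1(X)$ and $G_2(Y)$, which is the
identity.
\end{proof}

Let $\B$ be nondegenerate or slightly degenerate. Then $A'=\unit$ for every
simple commutative algebra $A$ in $\B$, and so $\FP(A)^2\leq\FP(\B)$. Hence
there is a maximal such $A$, and for it $\B_A^{\loc}$ is anisotropic. In the
nondegenerate case, the next result is part of \cite[Proposition~5.18]{OU}.

\begin{proposition}\label{prop:kernel}
Let $\B$ be nondegenerate or slightly degenerate. Up to braided equivalence,
there is only one anisotropic category of the form $\B_A^{\loc}$. We denote it
by $\B^{\an}$.
\end{proposition}
\begin{proof}
Suppose that $\D_i=\B_{A_i}^{\loc}$ is anisotropic for $i=1,2$. The center
$\Z=\Z(\B)$ contains $\B$ and $\oB$. These centralize each other and intersect
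in $\B'$. Place $A_1$ in $\B$ and $A_2$ in $\oB$, so that $A=A_1\otimes A_2$ is
a commutative algebra in $\Z$. The right adjoint of the free module functor
$\oB\to\Z_{A_1}$ sends the unit to $A_1\cap\B'=\unit$. This functor is
therefore an equivalence onto a tensor subcategory. It sends $A_2$ to $A$, so
$A$ is simple.

Choose a simple commutative algebra $L\supseteq A$ with $\FP(L)=\FP(\B)$.
Theorem~\ref{thm:galois} gives
\[
  \FP(\beta(A))=\frac{\FP(\B)}{\FP(A_1)\FP(A_2)}=\sqrt{\FP(\D_1)\FP(\D_2)}.
\]
Tensoring with $A_2$ and with $A_1$ defines braided functors from $\D_1$ and
$\overline{\D}_2$ to $\Z_A^{\loc}$, whose images centralize each other. Compose
them with the central functor $\Z_A^{\loc}\to\beta(A)$. By
Lemma~\ref{lem:embedding}(1), both $\D_1$ and $\overline{\D}_2$ embed in
$\beta(A)$. The displayed equality forces both embeddings to be equivalences.
Lemma~\ref{lem:embedding}(3) now gives $\D_1\simeq\D_2$.
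\end{proof}

\section{The structure of the Witt group}\label{sec:structure}

\subsection{The slightly degenerate Witt group}
For slightly degenerate $\B_1$ and $\B_2$, set
\[
  \B_1\bs\B_2=(\B_1\boxtimes\B_2)_R,\qquad R=\unit\oplus(\psi\boxtimes\psi).
\]
By Theorem~\ref{thm:algebras}, this category is slightly degenerate of
dimension $\FP(\B_1)\FP(\B_2)/2$. The product $\bs$ is associative and
commutative with unit $\sVect$. It commutes with taking local modules in either
factor.

Suppose that $\B_1$ and $\B_2$ are mutually centralizing subcategories of a
braided category and that $\B_1\cap\B_2=\sVect$. Then
\begin{equation}\label{eq:recognition}
  \B_1\vee\B_2\simeq\B_1\bs\B_2.
\end{equation}
Indeed, the algebra attached to $\B_1\boxtimes\B_2\to\B_1\vee\B_2$ contains
$R$, and it has dimension $2$ by \eqref{eq:join}.

Let $\sW$ be the set of equivalence classes of anisotropic slightly degenerate
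categories. By Proposition~\ref{prop:kernel}, it is a commutative monoid under
$(\B_1\bs\B_2)^{\an}$. By \eqref{eq:recognition} we have
$\B\bs\oB\subseteq\Z(\B)$. The forgetful functor onto $\B$ gives an algebra of
dimension $\FP(\B)/2$ in $\B\bs\oB$, whose category of local modules is
$\sVect$. Thus $\sW$ is a group, with $-[\B]=[\oB]$. There is a homomorphism
\[
  \sigma:\W\longrightarrow\sW,\qquad
  [\B]\longmapsto[(\B\boxtimes\sVect)^{\an}],
\]
because the canonical algebra of a center has only trivial local modules. The
fusion categories form a subgroup $\sW^{\sss}$, which is the group studied in
\cite[\S5]{DNO}.

\begin{lemma}\label{lem:mirror}
Let $\B_1,\B_2$ be anisotropic and slightly degenerate, and let $A$ be a simple
commutative algebra in $\B_1\bs\B_2$. Then there are tensor subcategories
$\sVect\subseteq\D_i\subseteq\B_i$ with $\D_1\simeq\overline{\D}_2$ and
$\FP(\D_i)=2\FP(A)$.
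\end{lemma}
\begin{proof}
By Lemma~\ref{lem:embedding}, $\B_1$ and $\B_2$ embed as central subcategories
of $(\B_1\bs\B_2)_A$. They generate this category, whose dimension is
$\FP(\B_1)\FP(\B_2)/2\FP(A)$. By \eqref{eq:join}, their intersection has
dimension $2\FP(A)$. Apply Lemma~\ref{lem:embedding}(3).
\end{proof}

\subsection{Prime factors}
Let $\B$ be anisotropic and slightly degenerate, and let
$\sVect\subseteq\D\subseteq\B$. Then $\D\cap\D'=\sVect$ by
Lemma~\ref{lem:embedding}(2). The same argument applies to $\D'$, so both
categories are slightly degenerate. Equations \eqref{eq:join},
\eqref{eq:centralizer} and \eqref{eq:recognition} give
\begin{equation}\label{eq:factor}
  \B\simeq\D\bs\D'.
\end{equation}
We call $\B$ \emph{prime} if it has exactly two tensor subcategories containing
$\sVect$. By \eqref{eq:factor}, every element of $\sW$ is a product of primes.

\begin{lemma}\label{lem:prime}
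In this setting, let $\cP\subseteq\B$ be a non-semisimple prime subcategory
containing $\B'$. Then $\cP\subseteq\D$ or $\cP\subseteq\D'$.
\end{lemma}
\begin{proof}
We first show that $\Ext^1(\unit,\psi)=0$. Let
$0\to\psi\to E\to\unit\to0$ be exact, and put $N=c_{E,E}^2-\id$. Since $\unit$
and $\psi$ are transparent, $N$ factors as
$E\otimes E\to\unit\to\psi\otimes\psi\to E\otimes E$. Hence $Nc_{E,E}=N$ and
$c_{E,E}N=-N$. As $N$ commutes with $c_{E,E}$, it vanishes. So $E$ generates a
symmetric subcategory, and the sequence splits by
Lemma~\ref{lem:embedding}(2).

Since $\cP$ is not semisimple, it contains a simple object $X$ with
$\Ext^1(\unit,X)\neq0$. We have just seen that $X\notin\sVect$. Use
\eqref{eq:factor} to regard $X$ as a simple $R$-module in $\D\boxtimes\D'$. Its
underlying object is semisimple, because it is a quotient of $Y\otimes R$ for
any simple subobject $Y$. By adjunction, it has a simple summand
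$Y_1\boxtimes Y_2$ with $\Ext^1(\unit,Y_1\boxtimes Y_2)\neq0$. The K\"unneth
formula gives $Y_1=\unit$ or $Y_2=\unit$. Since $X$ is a quotient of the free
module on this summand, it lies in $\D'$ or in $\D$. Finally, $X$ and $\psi$
generate $\cP$.
\end{proof}

\begin{theorem}\label{thm:super}
Choose one representative $\cP$ from each unordered pair
$\{[\cP],[\overline{\cP}]\}$ of non-semisimple primes. Then
\[
  \sW=\sW^{\sss}\oplus\bigoplus_{\cP\not\simeq\overline{\cP}}\ZZ\,[\cP]
  \oplus\bigoplus_{\cP\simeq\overline{\cP}}(\ZZ/2)\,[\cP].
\]
\end{theorem}
\begin{proof}
Factorization into primes shows that the right-hand side maps onto $\sW$. An
element of the right-hand side is represented by a product
\[
  \B_r=\F\bs\cP_1\bs\cdots\bs\cP_r,
\]
where $\F$ is an anisotropic fusion category, the $\cP_i$ are non-semisimple
primes, and $\cP_i\not\simeq\overline{\cP}_j$ for $i\neq j$. For injectivity,
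it suffices to show that $\B_r$ is anisotropic. Assume inductively that
$\B_{r-1}$ is. If $\B_r$ is not, Lemma~\ref{lem:mirror} gives a subcategory
$\cP\simeq\overline{\cP}_r$ of $\B_{r-1}$. It is contained in none of the
factors $\F,\cP_1,\dots,\cP_{r-1}$. By Lemma~\ref{lem:prime}, it centralizes all
of them. Then $\cP\subseteq\sVect$, a contradiction.
\end{proof}

\subsection{Return to nondegenerate categories}

\begin{lemma}\label{lem:base-change}
Let $\B$ be nondegenerate and anisotropic.
\begin{enumerate}
\item If $\unit$ is the only invertible object of $\B$, then
$\B\boxtimes\sVect$ is anisotropic.
\item If $(\B\boxtimes\sVect)^{\an}$ is semisimple, then so is $\B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A\neq\unit$ be a simple commutative algebra in $\B\boxtimes\sVect$. Since
$\B$ embeds in $(\B\boxtimes\sVect)_A$, we have $\FP(A)\leq2$. Since
$A\cap\B=\unit$, we get $A=\unit\oplus(f\boxtimes\psi)$. Here $f$ is
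invertible of order two with self-braiding $-1$. This proves (1).

For (2), we may assume that $(\B\boxtimes\sVect)_A^{\loc}$ is semisimple for
such an $A$. Let $P$ be the projective cover of $\unit$. Its double braiding
with $f$ is an involution of an indecomposable object, hence a scalar. The
scalar is $1$ because $P$ maps onto $\unit$. Thus $P\otimes A$ is local, and
$P\otimes A\to A$ splits. So $\unit$ is projective.
\end{proof}

We need the following facts about fusion categories. The restriction
$\sigma:\W^{\sss}\to\sW^{\sss}$ is surjective \cite{JFR}. Its kernel is cyclic
of order $16$, generated by the class of any Ising category \cite[\S5]{DNO}.
This kernel lies in $2\W^{\sss}$, because twice the class of $\mathfrak{sl}_2$
at level $6$ is the Ising class of $\mathfrak{so}_9$ at level $1$
\cite[\S6.4]{DMNO}.

\begin{proposition}\label{prop:split}
We have $\sigma^{-1}(\sW^{\sss})=\W^{\sss}$, and
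$\W\cong\W^{\sss}\oplus\ZZ^{(I)}\oplus(\ZZ/2)^{(I')}$ for some sets $I,I'$.
\end{proposition}
\begin{proof}
The first claim is Lemma~\ref{lem:base-change}(2). It shows that
$\W/\W^{\sss}$ embeds in $\sW/\sW^{\sss}$. By Theorem~\ref{thm:super}, it is
therefore of the form $\ZZ^{(I)}\oplus(\ZZ/2)^{(I')}$. It remains to lift
elements of order two.

Let $x\in\W$ with $2x\in\W^{\sss}$. After subtracting an element of
$\W^{\sss}$, we may assume that $\sigma(x)$ has zero component in $\sW^{\sss}$.
Then $\sigma(2x)=0$. Hence $2x=2y$ for some $y\in\W^{\sss}$, and $x-y$ is the
required lift.
\end{proof}

\section{An infinite family of anisotropic categories}\label{sec:family}

Fix a prime $\ell=2n-1\geq11$ and a primitive $\ell$-th root of unity $q$. Set
\[
  \eta=\pi/\ell,\qquad \zeta=e^{2\pi i/\ell},\qquad
  K=\mathbb{Q}(\zeta+\zeta^{-1}).
\]

\subsection{Tilting modules}
Consider the root system $\{\pm e_i\pm e_j\}$ of type $D_n$, with Weyl group
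$W$, root lattice $Q$ and $\rho=(n-1,\dots,1,0)$. Its Coxeter number is
$\ell-1$. Put
\[
  \alpha_0=-e_1-e_2,\qquad \alpha_i=e_i-e_{i+1}\ \ (1\leq i<n),\qquad
  \alpha_n=e_{n-1}+e_n.
\]
The affine Dynkin diagram is a tree with leaves $0,1,n-1,n$. We write $i\sim j$
for adjacency and set $C_{ij}=|(\alpha_i,\alpha_j)|$. The group
$W\ltimes\ell Q$ is generated by the reflections $s_0,\dots,s_n$, where
$s_0(\mu)=(\ell-\mu_2,\ell-\mu_1,\mu_3,\dots,\mu_n)$. We write $\varepsilon$ for
its sign character, and $w\cdot\lambda=w(\lambda+\rho)-\rho$.

Let $w_i=s_0\cdots s_i$ be the product along the path from $0$ to $i$. For
$2\leq j\leq n-1$,
\begin{equation}\label{eq:wj}
  w_j(\mu)=(\ell-\mu_{j+1},\ \ell-\mu_1,\ \mu_2,\dots,\mu_j,\ \mu_{j+2},\dots,\mu_n).
\end{equation}
In partition notation, we find
\begin{equation}\label{eq:weights}
\begin{gathered}
  w_0\cdot0=(2,2),\qquad w_1\cdot0=(3,3,2),\qquad w_j\cdot0=(j+1,2,1^{j-1}),\\
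  w_0\cdot e_1=(2,1),\qquad w_j\cdot e_1=(j+1,1^j).
\end{gathered}
\end{equation}
The weights for $w_n$ are those for $w_{n-1}$ with the last coordinate negated.

Let $\T$ be the ribbon category of tilting modules over Lusztig's quantum group
$U_q(\mathfrak{so}_{2n})$ with weights in $\ZZ^n$ \cite{And}. It is graded by
the parity of the sum of the coordinates. The indecomposable tilting module of
highest weight $\lambda$ is denoted by $T(\lambda)$. The open fundamental alcove
contains $\lambda+\rho$ only for $\lambda=0$ and $\lambda=e_1$. Set
\[
  V=T(e_1),\qquad P_i=T(w_i\cdot0),\qquad P_i'=T(w_i\cdot e_1).
\]
A \emph{wall module of type $i$} is a module $T(w_i\cdot\lambda)$, where
$\lambda+\rho$ lies on the $i$-th wall of the closed fundamental alcove and on
no other wall. Every type occurs. Let $\cI$ consist of the direct sums of
indecomposable tilting modules other than $\unit$, $V$, the $P_i$, the $P_i'$
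and the wall modules.

The $w_i$ form the canonical right cell inside the cell of elements with a
unique reduced expression, and their $W$-graph is the affine Dynkin diagram
\cite[\S3]{Lus}. Soergel's character formula \cite{Soe} and Ostrik's
description of tensor ideals \cite{Ost} therefore give the following.
\begin{enumerate}
\item[(T1)] $\cI$ is a thick tensor ideal. The $P_i$, the $P_i'$ and the wall
modules span a thick tensor ideal $\cQ$ of the quotient $\T/\cI$.
\item[(T2)] A wall module of type $i$ is a simple Weyl module. Its translations
to the two regular blocks are $P_i$ and $P_i'$. The Weyl factors of $P_i$ have
highest weights $w_i\cdot0$ and $w_is_i\cdot0$, and similarly for $P'_i$.
\item[(T3)] Modulo $\cI$, the translation of $P_j$ or $P_j'$ to the block of a
wall module of type $i$ is the sum of $C_{ij}$ copies of that module.
\end{enumerate}

Let $S^k$ and $\Lambda^m$ be the Weyl modules of highest weights $(k)$ and
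$(1^m)$. The symbol $\Lambda^n$ stands for either of the two modules of highest
weight $(1^{n-1},\pm1)$. For $2\leq m\leq n$, the module $\Lambda^m$ is a wall
module of type $0$, and so is $S^2$. For $3\leq k\leq n-1$, formula
\eqref{eq:wj} shows that $S^k$ is a wall module of type $k-1$.

The map $\lambda\mapsto\mu=\lambda+\rho$ identifies the linkage classes of each
parity with the $W$-orbits in $\FF_\ell^n$. The stabilizers in $W$ are generated
by reflections. Since $\FF_\ell/\{\pm1\}$ has exactly $n$ elements, the orbit of
$\rho$ is the only regular one. Wall modules correspond to the orbits on which
exactly one positive root vanishes. In such an orbit, the coordinates of $\mu$,
taken up to sign, repeat one value $a\neq0$ and omit one value $b\neq\pm a$.
The pair $(\pm a,\pm b)$ determines one orbit if $b\neq0$ and two orbits if
$b=0$. This gives $n(n-1)$ orbits. The twist of the wall module is
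\begin{equation}\label{eq:twist}
  q^{(\mu,\mu)-(\rho,\rho)}=q^{a^2-b^2}\neq1.
\end{equation}

\subsection{The categories \texorpdfstring{$\B_\ell$}{B}}
The following is an instance of the constructions of \cite{BEO,CEO}. We give a
proof, since we need the precise structure of the projective objects.

\begin{proposition}\label{prop:envelope}
There are a ribbon finite tensor category $\tB$ and a ribbon functor
$\T/\cI\to\tB$ that identifies $\cQ$ with the projective objects of $\tB$. Let
$X_i$ and $X_i'$ be the heads of $P_i$ and $P_i'$.
\begin{enumerate}
\item The wall modules are simple in $\tB$. We have $X_0=\unit$ and $X_0'=V$.
\item The Loewy layers of $P_i$ are $X_i$, $\bigoplus_{j\sim i}X_j$, $X_i$, and
similarly for $P_i'$.
\item The twist of $P_i$ is unipotent and is not the identity.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\tB$ be the category of linear functors $\cQ^{\mathrm{op}}\to\Vect$. An
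object $Z\in\T$ acts on it by $(Z\otimes M)(P)=M(Z^*\otimes P)$. This functor is
exact, it is biadjoint to the action of $Z^*$, and it extends the action on
$\cQ$.

By (T2), each wall module forms a semisimple block. By (T2), (T3) and
adjunction, each of the two other blocks has Cartan matrix $(C_{ij})$. As a
translation of a simple injective object, $P_i$ is injective. Biadjunction also
gives $\dim\Hom(M,P_i)=\dim\Hom(P_i,M)$, so the socle of $P_i$ is $X_i$.
Distinct neighbors $j,k$ of $i$ have $C_{jk}=0$. Hence the middle layer is
semisimple, which proves (2).

Let $\unit\in\tB$ be the restriction of $\Hom_{\T/\cI}(-,T(0))$ to $\cQ$. Then
$P\otimes\unit\cong P$ for $P\in\cQ$. In particular, $\unit$ and
$V\otimes\unit$ are nonzero. The Weyl factors in (T2) identify them with $X_0$
and $X_0'$.

Consider the objects $M$ such that $P\otimes M$ is projective for all
$P\in\cQ$. They include $X_0$, $X_0'$ and the projective objects. Their class is
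closed under direct summands. It has the two-out-of-three property for short
exact sequences, since projective objects are injective. By (2) and induction
along the tree, it contains every simple object, and hence every object.

Extend the tensor product, braiding and twist from $\cQ$ to $\tB$ by right
exactness. The unit is $\unit$. For $0\neq P\in\cQ$, the exact functor
$P\otimes-$ is faithful, because $P^*\otimes P\to\unit$ is epic. By the previous
paragraph, it splits every short exact sequence. It follows that the tensor
product is exact in each variable. Every object is a cokernel of a map between
dualizable objects, and so is dualizable. Thus $\tB$ is a ribbon finite tensor
category.

For (3), lift $P_i$ to a tilting module over $\CC[v]_{(v-q)}$. Its twist
$\theta$ has two eigenvalues $\theta_1,\theta_2$. They are distinct powers of
$v$, both equal to $1$ at $v=q$, so their difference has a simple zero. If
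$\theta$ were scalar at $v=q$, then $(\theta-\theta_1)/(\theta_2-\theta_1)$
would be a nontrivial idempotent of the lift. This is impossible. Finally,
$\End_\T(P_i)\to\End_{\tB}(P_i)$ is a surjection between two-dimensional spaces.
\end{proof}

We define $\B=\B_\ell$ to be the even part of $\tB$. Its simple objects are
$X_0,\dots,X_n$, which form the \emph{principal block}, and $n(n-1)$ wall
modules. Projective objects have categorical dimension zero, so the vector
$(\dim X_i)$ lies in the kernel of $(C_{ij})$. Hence
\begin{equation}\label{eq:qdim}
  \dim X_i=\pm1\ \text{ if $i$ is a leaf},\qquad \dim X_i=\pm2\ \text{ otherwise}.
\end{equation}
The coordinates of the weights of $(\Lambda^m)^*\otimes\Lambda^m$ are at most
$2$. By \eqref{eq:weights}, no $P_i$ with $i\neq0$ is a summand of this
projective object. Thus
\begin{equation}\label{eq:Lambda}
  (\Lambda^m)^*\otimes\Lambda^m\cong P_0\oplus(\text{wall modules})
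  \qquad(2\leq m\leq n).
\end{equation}

For a simple object $X$, let $\chi_X(Y)$ be the scalar by which the partial
trace over $Y$ of the double braiding acts on $X$. Then $\chi_X$ is a character
of the Grothendieck ring. If $X$ is a composition factor of $T(\lambda)$, then
$\chi_X(Z)=\ch Z(q^{2(\lambda+\rho)})$ for $Z\in\T$. In particular, these
characters, restricted to even $Z$, separate the blocks of $\B$.

\begin{lemma}\label{lem:nondegenerate}
The category $\B$ is nondegenerate, and $\tB$ contains an odd invertible object
$J$ with $J\otimes J\cong\unit$.
\end{lemma}
\begin{proof}
Let $X$ be a transparent simple object of $\B$. Then $\chi_X=\chi_\unit$, so
$X$ lies in the principal block. Likewise, $\Lambda^2\otimes X$ lies in the
block of $\Lambda^2$. Hence $\Hom((\Lambda^2)^*\otimes\Lambda^2,X)\neq0$, and
\eqref{eq:Lambda} gives $X=\unit$. Since $\Ext^1(\unit,\unit)=0$, the M\"uger
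center is trivial. By \eqref{eq:centralizer}, the centralizer of $\B$ in $\tB$
has dimension $2$. Its even part is $\Vect$, so its odd part provides $J$.
\end{proof}

\subsection{Frobenius--Perron dimensions}
Let $\nu=(1,1,2,3,\dots,n-2,0)$, and let $t$ be the point of the maximal torus
with $e^\lambda(t)=\zeta^{(\lambda,\nu)}$.

\begin{lemma}\label{lem:FP-character}
There is a unique simple object $X\in\B$ with $\chi_X=\FP$ on $\B$, and it is a
wall module. We have $\FP(Z)=\ch Z(t)$ for all $Z\in\T$. All objects of $\tB$
have their Frobenius--Perron dimension in $K$, and
\begin{equation}\label{eq:inequality}
  \FP(S^j)<\FP(\Lambda^{j+1})\qquad(1\leq j\leq n-1).
\end{equation}
\end{lemma}
\begin{proof}
Since $\B$ is nondegenerate, partial traces of the double braiding embed its
complexified Grothendieck ring in $\End(\id_\B)$ \cite{Sh17,Sh19}. Hence every
character of this ring is of the form $\chi_X$. Choose $X$ with $\chi_X=\FP$ on
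$\B$. As $\chi_X(J)=\pm1$, the two characters agree on the odd part up to a
common sign.

At the regular orbit, the character of $V$ is $1$. At the orbits of the wall
modules, it is
\[
  1+2\cos(2x\eta)-2\cos(2y\eta),\qquad 1\leq x\leq n-1,\quad 0\leq y\leq n-1,\quad x\neq y.
\]
Here $\zeta^{\pm x}$ are the repeated eigenvalues and $\zeta^{\pm y}$ the
omitted ones. The absolute value is largest only at $(x,y)=(1,n-1)$, where the
value is positive. This is the orbit of $t$. Since $\FP$ dominates every
character, the first two assertions follow. For any $M$, we have
$\FP(M)=\FP(M\otimes P_0)/\FP(P_0)\in K$.

Put $c=2\cos\eta+2\cos2\eta$. On the vector representation,
\[
  \det(1-zt)=(1-z^\ell)(1-z)\,\frac{1-2z\cos2\eta+z^2}{1+2z\cos\eta+z^2}.
\]
Expanding $(1-z^2)/\det(1-zt)$ and $\det(1+zt)$ gives $\FP(V)=1+c$ and
\[
  \FP(S^k)=c\,\frac{\sin(2k-1)\eta}{\sin\eta},\qquad
  \FP(\Lambda^k)=c\,\frac{\sin(k-\frac12)\eta}{\sin(\eta/2)},\qquad
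  \FP(\Lambda^n)=\frac{c}{2\sin(\eta/2)}
\]
for $2\leq k\leq n-1$. The double angle formula gives
$\FP(S^j)\leq\FP(\Lambda^j)<\FP(\Lambda^{j+1})$ for $1\leq j\leq n-2$. Finally,
$\FP(S^{n-1})=2c\cos\eta<\FP(\Lambda^n)$, because $4\sin(\eta/2)<1$.
\end{proof}

Set $d_i=\FP(X_i)$. Let $\gamma=e_1-e_2$, which is the only positive root
orthogonal to $\nu$ modulo $\ell$. Dimension formulas of the following shape are
conjectured in \cite{OU}.

\begin{proposition}\label{prop:dimension}
We have
\begin{equation}\label{eq:dimension}
  \FP(\B)=\ell^{\,n+2}\prod_{\alpha>0,\ \alpha\neq\gamma}|1-\zeta^{(\alpha,\nu)}|^{-2}.
\end{equation}
This number generates $\mathfrak p^{\ell}$, where $\mathfrak p$ is the prime of
$K$ above $\ell$. Moreover, $d_{n-1}=d_n$ and
\begin{equation}\label{eq:bound}
  \FP(\B)<7\,(d_0+d_2+d_3+\dots+d_{n-1})^2.
\end{equation}
\end{proposition}
\begin{proof}
We express the contribution of each block through one function, and then apply
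Plancherel's formula. Define $\Phi:\FF_\ell^n\to\CC^n$ by
\[
  \Phi(\mu)=\sum_{w\in W}\varepsilon(w)\,\zeta^{(w\mu,\nu)}\,w^{-1}\gamma.
\]
Then $\Phi(w\mu)=\varepsilon(w)w\Phi(\mu)$. So $\Phi(\mu)$ is proportional to
every root orthogonal to $\mu$ modulo $\ell$, and it vanishes if there are two
such positive roots. Differentiate the numerator and the denominator of Weyl's
formula at $t$ in the direction $\gamma$. The Weyl character of highest weight
$\mu-\rho$ then takes the value $(\mu,\Phi(\mu))/D$ at $t$, where
\[
  |D|^2=4\prod_{\alpha>0,\ \alpha\neq\gamma}|1-\zeta^{(\alpha,\nu)}|^2.
\]

\emph{Step 1: the blocks.}
Put $y=w_is_i$. It sends the $i$-th simple affine root to the sum of the simple
affine roots along the path from $0$ to $i$. Thus the wall between the alcoves of
$y$ and $w_i$ has equation $(\gamma_i,\mu)=\ell$, where $-\gamma_i$ is the image
of $\alpha_i$ under the linear part of $y$.

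For a wall module $T(\mu-\rho)$ of type $i$, we have $\Phi(\mu)\in\CC\gamma_i$
and $(\gamma_i,\mu)=\ell$. Its block therefore contributes
$\ell^2|\Phi(\mu)|^2/2|D|^2$ to $\FP(\B)$.

The Weyl factors of $P_i$ correspond to $\mu=y(\rho)$ and
$s_{\gamma_i}\mu+\ell\gamma_i$. Adding their characters gives
\[
  \FP(P_i)=\frac{\ell\,(\gamma_i,\Phi(\mu))}{D}
  =\varepsilon(w_i)\frac{\ell\,(\alpha_i,\Phi(\rho))}{D}.
\]
On the other hand, $\FP(P_i)=\sum_jC_{ij}d_j$ and
$C_{ij}=\varepsilon(w_i)\varepsilon(w_j)(\alpha_i,\alpha_j)$. Hence
\begin{equation}\label{eq:u}
  u:=\sum_j\varepsilon(w_j)d_j\alpha_j=\frac{\ell\,\Phi(\rho)}{D}.
\end{equation}
The principal block contributes
$\sum_id_i\FP(P_i)=(u,u)=\ell^2|\Phi(\rho)|^2/|D|^2$.

\emph{Step 2: the total dimension.}
The regular orbit has $|W|$ elements, and the orbit of a wall module has $|W|/2$.
Therefore
\[
  \FP(\B)=\frac{\ell^2}{|W|\,|D|^2}\sum_{\mu\in\FF_\ell^n}|\Phi(\mu)|^2.
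\]
The terms $w$ and $s_\gamma w$ of $\Phi$ are equal. So $\Phi$ is a combination
of $|W|/2$ distinct characters of $\FF_\ell^n$, with coefficients of squared
norm $8$. The sum is thus $4|W|\ell^n$, and $\FP(\B)=4\ell^{n+2}/|D|^2$. This is
\eqref{eq:dimension}. Each factor $|1-\zeta^{(\alpha,\nu)}|^2$ generates
$\mathfrak p$, and $(\ell)=\mathfrak p^{n-1}$. The exponent of $\mathfrak p$ is
therefore $(n+2)(n-1)-(n(n-1)-1)=\ell$.

\emph{Step 3: the coordinates of $u$.}
Negating the last coordinate normalizes $W$ and fixes $\rho$, $\nu$ and
$\gamma$. Hence $u_n=0$. Now let $k<n$ and $j=\rho_k=n-k$. The $k$-th coordinate
of $\Phi(\rho)$ is half of the corresponding sum over all signed permutations,
weighted by the sign of the underlying permutation. The terms with
$we_k=\pm e_1$ and those with $we_k=\pm e_2$ contribute equally. This gives
\[
  |\Phi(\rho)_k|=2\sin(2j\eta)\,|H^{(n-1,j)}|,
\]
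where $H^{(n-1,j)}$ is the minor of $H=(2\cos2ab\eta)_{0\leq a,b\leq n-1}$
obtained by deleting row $n-1$ and column $j$. We have $H=\sqrt\ell\,GOG$, where
$G=\mathrm{diag}(\sqrt2,1,\dots,1)$ and $O$ is the symmetric orthogonal matrix of
the Fourier transform on even functions on $\FF_\ell$. By Cramer's rule,
$|H^{(n-1,j)}|=4\ell^{n/2-1}\cos j\eta$. Thus
\[
  |u_k|=\frac{4\sqrt{\FP(\B)}}{\ell}\,f(n-k),\qquad f(j)=\sin(2j\eta)\cos(j\eta).
\]

\emph{Step 4: the estimate.}
By \eqref{eq:u}, the numbers $|u_1|,\dots,|u_n|$ are
\[
  d_1-d_0,\quad d_0+d_1+d_2,\quad d_2+d_3,\ \dots,\ d_{n-3}+d_{n-2},\quad
  d_{n-2}+d_{n-1}+d_n,\quad |d_n-d_{n-1}|.
\]
Hence $d_{n-1}=d_n$, and
\[
  d_0+d_2+\dots+d_{n-1}=\frac12\Bigl(\sum_{k=2}^{n-1}|u_k|-|u_1|\Bigr)
  =\frac{2\sqrt{\FP(\B)}}{\pi}\,\eta\Sigma,
\]
where
\[
  \Sigma=\sum_{j=1}^{n-1}f(j)-2f(n-1)
  =\frac14\Bigl(\cot\frac\eta2+\cot\frac{3\eta}2\Bigr)-2\sin\eta\,\sin\frac\eta2.
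\]
We have $\cot z\geq1/z-z/2$ for $0<z<1$. Since $\eta\leq\pi/11$, we obtain
$\eta\Sigma\geq\frac23-\frac{\eta^2}4-\eta^3>0.62$. As $(\pi/1.24)^2<7$, this
proves \eqref{eq:bound}.
\end{proof}

\subsection{Commutative algebras in \texorpdfstring{$\B_\ell$}{B}}
The next two lemmas treat the two kinds of algebra that can arise.

\begin{lemma}\label{lem:split}
Let $A$ be a simple commutative algebra in the principal block. Suppose that
$A\cong A^*$ as $A$-modules and that $\unit$ has multiplicity one in $A$. Then
$A=\unit$. Moreover, $X_1\cong J\otimes V$.
\end{lemma}
\begin{proof}
Let $F:\tB\to\tB_A$ be the free module functor. Since $A\cong A^*$, it is both
left and right adjoint to the forgetful functor. Fix $1\leq j\leq n-1$ and let
$Y=J\otimes(\Lambda^{j+1})^*$, a simple projective object. By
\eqref{eq:Lambda},
\[
  \End(FY)\cong\Hom(Y^*\otimes Y,A)\cong\Hom(P_0,A)=\CC.
\]
Let $N$ be a simple quotient of $FY$. Then $Y$ is a subobject of $N$, and hence
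a direct summand. So there is a nonzero module map $N\to FY$. The composite
$FY\to N\to FY$ is a nonzero scalar, and therefore $FY$ is simple.

The functor $F$ preserves $\FP$. By \eqref{eq:inequality}, there is no nonzero
map $F(S^j)\to FY$. Equivalently,
\[
  \Hom(S^j\otimes\Lambda^{j+1},J\otimes A)=0.
\]
A tilting module contains the indecomposable tilting module of its highest
weight as a summand. By \eqref{eq:weights}, every $P_i'$ with $i\neq1$ is thus a
summand of some $S^j\otimes\Lambda^{j+1}$. So $X_1'$ is the only composition
factor of $J\otimes A$. It follows that $J=X_1'$ and $A=\unit$.

The equality $J=X_1'$ holds unconditionally, as we may take $A=\unit$. Tensoring
with $J$ therefore induces an automorphism of the affine Dynkin diagram that
sends $0$ to $1$. Since $n\geq6$, it sends $1$ to $0$. Thus $J\otimes X_1=V$.
\end{proof}

\begin{lemma}\label{lem:large}
Every simple commutative algebra $A$ in $\B$ satisfies $7\,\FP(A)^2\leq\FP(\B)$.
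\end{lemma}
\begin{proof}
Suppose not, and put $\cS=\B_A^{\loc}$. Then $\FP(\cS)=\FP(\B)/\FP(A)^2<7$. By
Proposition~\ref{prop:dimension}, this algebraic integer generates an odd power
of $\mathfrak p$. In particular, $\cS\neq\Vect$. The number of invertible objects
of $\cS$ divides the dimension of the subcategory that they generate, and hence
divides $\FP(\cS)$. It is thus a power of $\ell$ smaller than $7$, so it is $1$.

Let $X\neq\unit$ be a simple object of $\cS$. Its dimension $d$ in $\cS$ is its
dimension in $\B$ divided by $\FP(A)$, so $d\in K$. If $d<2$, then
$d=2\cos(\pi/m)$ with $m\geq4$ by Kronecker's theorem, and $d\in K$ forces
$m=\ell$. In all cases $d>1.9$. Since $1+2\cdot1.9^2>7$, the only simple objects
are $\unit$ and $X$.

If $X$ is not projective, then neither is $\unit$, and
$\FP(\cS)\geq2+d(d+1)>7$. So $X$ is projective, and $\cS$ is semisimple because
$\Ext^1(\unit,\unit)=0$. Then $d^2=1+ad$ for an integer $a$. From
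$1.9<d<\sqrt6$ we get $d=1+\sqrt2$, which is not in $K$.
\end{proof}

\begin{theorem}\label{thm:anisotropic}
The category $\B_\ell$ is anisotropic.
\end{theorem}
\begin{proof}
Let $A$ be a simple commutative algebra in $\B$. We reduce to the principal
block and then examine the indecomposable summand of $A$ that contains the unit.

The twist $\theta_A$ is an algebra automorphism. It has finite order by
Lemma~\ref{lem:elementary}(1), so its eigenspaces $A_s$ grade $A$. By
\eqref{eq:twist}, $A_1$ is the component of $A$ in the principal block, and the
other $A_s$ are sums of wall modules. Suppose that $A_1=\unit$ and $A_s\neq0$
for some $s\neq1$. Simplicity gives $A_sA_{s^{-1}}=\unit$. Then some wall module
is invertible by Lemma~\ref{lem:elementary}(2), although it is projective. It
therefore suffices to treat the subalgebra $A_1$, and we assume that
$\theta_A=\id$.

By Proposition~\ref{prop:envelope}(3), $A$ has no projective summand. By
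Proposition~\ref{prop:envelope}(2), it then has Loewy length at most two. Color
the affine Dynkin diagram with two colors, so that adjacent vertices have
different colors. The head of one color and the radical of the other color
together form a direct summand. Hence, in each non-simple indecomposable summand
of $A$, the composition factors of one color form the socle and the others form
the head. Note that $0$ and $1$ have the same color.

We claim that $\Hom(X_1,A)=0$. By Lemma~\ref{lem:split},
\[
  X_1\otimes X_1\cong V\otimes V\cong\unit\oplus S^2\oplus\Lambda^2.
\]
If $X_1\subseteq A$, then $X_1X_1\subseteq\unit$, so $\unit\oplus X_1$ is a
subalgebra. It is simple, so $X_1X_1=\unit$ and $X_1$ is invertible. This
contradicts $\FP(V)>1$.

Decompose $A$ into indecomposable objects. Since $\Hom(\unit,A)=\CC$, the unit
map factors through a single summand, say as $\iota:\unit\to M$.

\emph{Case 1: $\dim M\neq0$.}
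The multiplication of $A$ provides a retraction of $\iota\otimes\id_M$. Hence
$\iota\otimes\id_{M\otimes M^*}$ is split monic. Since $\unit$ is a summand of
$M\otimes M^*$, so is $\iota$. Thus $M=\unit$. The pairing
$A\otimes A\to A\to\unit$ is nondegenerate because $A$ is simple. So $A\cong A^*$
as $A$-modules, and $\Hom(A,\unit)=\CC$. The complement of $\unit$ in $A$ has
$\unit$ neither in its socle nor in its head, and hence not as a composition
factor. Lemma~\ref{lem:split} gives $A=\unit$.

\emph{Case 2: $\dim M=0$.}
Here $M$ is not simple, and $X_0$ and $X_1$ can occur only in its socle.
Therefore $[M:X_0]=1$ and $[M:X_1]=0$. By \eqref{eq:qdim} and parity, $X_{n-1}$
or $X_n$ occurs in $M$. The composition factors of an indecomposable object span
a connected subgraph of the diagram. So $X_2,\dots,X_{n-2}$ all occur, and
\[
  \FP(A)\geq d_0+d_2+\dots+d_{n-1}.
\]
Together with \eqref{eq:bound}, this contradicts Lemma~\ref{lem:large}.
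\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:family}}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
We have shown that $\B=\B_\ell$ is modular and anisotropic, with $n^2+1$ simple
objects. By \eqref{eq:qdim}, it has at most four invertible objects. Their number
divides $\FP(\B)$, so it is $1$. By Lemma~\ref{lem:embedding}(2), the only
symmetric subcategory of $\B$ is then $\Vect$.

Let $\D\subseteq\B$ be a tensor subcategory. Then $\D\cap\D'=\Vect$. Every
non-semisimple tensor subcategory contains $X_2$, since this is the only simple
object $X$ with $\Ext^1(\unit,X)\neq0$. So one of $\D$ and $\D'$ is semisimple.
Its simple objects have nonzero dimension and hence trivial twist. It is
therefore symmetric, and equal to $\Vect$. By \eqref{eq:centralizer}, $\D$ is
$\Vect$ or $\B$.

By Lemma~\ref{lem:base-change}(1), it follows that
$\cP_\ell=\B_\ell\boxtimes\sVect$ is a non-semisimple prime representing
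$\sigma[\B_\ell]$. It determines $\B_\ell$, which is the subcategory generated by
the projective cover of $\unit$. The dimensions \eqref{eq:dimension} distinguish
different primes $\ell$. By Theorem~\ref{thm:super}, it remains to show that
$\B\not\simeq\oB$.

A monoidal automorphism of $\id_\B$ has finite order, so it acts on $P_0$ by a
scalar. This scalar is $1$, and $P_0$ generates $\B$. Thus $\B$ has a unique
ribbon structure, which any braided equivalence $\B\to\oB$ must preserve. Let $X$
be the simple object of Lemma~\ref{lem:FP-character}. Reversing the braiding
replaces $\chi_X(Y)$ by $\chi_X(Y^*)$, so $X$ has the same characterization in
$\oB$. An equivalence would therefore give $\theta_X=\theta_X^{-1}$. This
contradicts \eqref{eq:twist}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The decomposition is Proposition~\ref{prop:split}, and $I$ is infinite by
Theorem~\ref{thm:family}. The torsion subgroup of $\W^{\sss}$ has exponent $32$
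by \cite[\S5]{DNO}, and the remaining summands contribute only torsion of order
two.
\end{proof}

\begin{remark}
The construction of $\B_\ell$ also makes sense for $\ell=7$, but
\eqref{eq:bound} fails there. We expect $\B_7$ to be equivalent to the example
of \cite{OU}; we have not proved this.
\end{remark}

Theorem~\ref{thm:main} does not determine the cardinalities of $I$ and $I'$.

\begin{question}
Is $I'$ nonempty? Is $\W$ countable?
\end{question}

\end{document}
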